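\documentclass[11pt,reqno]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,times}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\def\e{{\rm e}}
\def\dd{{\rm d}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\de{\partial}
\newcommand{\uu}{\boldsymbol{u}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\one}{\mathbf{1}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\title[Enhanced diffusion with no-slip walls]{Optimal enhanced diffusion by steady flows with no-slip walls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how fast a smooth incompressible flow that vanishes on the walls of a container can homogenize a scalar of small diffusivity $\kappa$. In every smooth bounded domain of $\R^3$, whatever its topology, we construct a steady flow of this kind for which all mean-free data decay at rate $\kappa^{1/3}$, with no logarithmic loss. No uniformly smooth no-slip flow, steady or not, has a better rate.
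\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^3$ be a bounded connected open set with $C^\infty$ boundary, and let $\uu$ be a divergence-free velocity field obeying the no-slip condition $\uu|_{\de\Omega}=0$. A tracer that cannot leave $\Omega$ evolves according to
\begin{equation}\label{eq:AD}
\de_t\rho+\uu\cdot\nabla\rho=\kappa\Delta\rho,\qquad \de_\nu\rho|_{\de\Omega}=0,\qquad \rho(0)=\rho_0 .
\end{equation}
Without stirring, $\rho$ needs a time of order $1/\kappa$ to approach its mean. We ask by how much the best choice of $\uu$ shortens this time, and measure the gain as Coti Zelati and Drivas do in \cite{CZD}.

\begin{definition}\label{def:rate}
The field $\uu$ has enhanced diffusion rate $r(\kappa)$ if there is a constant $C$ such that, for all small $\kappa$ and all mean-free $\rho_0\in L^2(\Omega)$,
\[
\|\rho(t)\|_{L^2}^2\le C\e^{-r(\kappa)t}\|\rho_0\|_{L^2}^2,\qquad t\ge0 .
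\]
\end{definition}

Unlike in \cite{CZD}, no mean-free datum is excluded here. In a bounded planar domain this would force $r(\kappa)\lesssim\kappa$ for every steady flow, since the stream function is left unchanged by transport. Three is therefore the lowest dimension in which the question is of interest for steady flows.

\subsection{Flows without walls}
Constantin, Kiselev, Ryzhik and Zlato\v s \cite{CKRZ} characterized the steady flows that enhance diffusion, without giving rates. For a shear flow with critical points of order $j$, data with zero streamline averages decay at rate $\kappa^{j/(j+2)}$ \cite{BCZ,Wei}. These exponents were shown to be optimal in \cite{CZD}, where $\kappa^{1/3}$ was also identified as the limit for Lipschitz shears. The latter bound extends to planar Hamiltonian flows \cite{BCM}.

Rates valid for all mean-free data have been obtained from chaotic flows. Exponential mixing yields the rate $|\log\kappa|^{-2}$ \cite{CZDE,FI}. The rate $|\log\kappa|^{-1}$ is reached on the torus by random flows \cite{BBP,Melzi} and by a time-periodic Lipschitz flow \cite{ELM}. Jiang and Zhang \cite{JZ} recently built a smooth steady flow on $\T^3$ that mixes exponentially.

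\subsection{No-slip flows}
Fluid close to a no-slip wall is renewed very slowly, and it ends up controlling the decay in the whole container. This effect is well documented in the physics literature \cite{LT,Gou}. The rigorous result nearest to ours is that of MacKay \cite{MacKay}, who started from a torus automorphism and obtained a steady mixing no-slip flow in a container of a special shape. To our knowledge, no quantitative enhanced rate on all mean-free data was known for a steady no-slip flow in any domain.

\subsection{The main result}
We find the optimal rate in every domain, and show that a steady flow attains it.

\begin{theorem}\label{thm:main}
Let $\Omega\subset\R^3$ be a bounded connected open set with $C^\infty$ boundary.
\begin{enumerate}
\item[1.] There exist a time-independent divergence-free field $\uu\in C^\infty(\overline\Omega)$ with $\uu|_{\de\Omega}=0$ and constants $c,\kappa_0>0$ such that, for $\kappa\in(0,\kappa_0]$ and every mean-free $\rho_0\in L^2(\Omega)$,
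\[
\|\rho(t)\|_{L^2}^2\le \e^{\pi-c\kappa^{1/3}t}\|\rho_0\|_{L^2}^2,\qquad t\ge0 .
\]
\item[2.] Let $\uu\in L^\infty(0,\infty;C^2(\overline\Omega))$ be any divergence-free field with $\uu|_{\de\Omega}=0$. There is $c>0$ such that, for each small $\kappa$, some mean-free $\rho_0\neq0$ satisfies $\|\rho(t)\|_{L^2}\ge\frac12\|\rho_0\|_{L^2}$ for $t\le c\kappa^{-1/3}$. In particular, every enhanced diffusion rate of $\uu$ obeys $r(\kappa)\lesssim\kappa^{1/3}$.
\end{enumerate}
\end{theorem}

The substance lies in the first point. The second is a boundary layer version of the test in \cite{CZD}, where the datum is placed in the slowest part of the flow. Being smooth and no-slip, the field in the first point is a steady solution of the Navier--Stokes equations with a smooth steady force. It is specially designed, and we make no claim about typical flows.

\medskip
\noindent\textbf{Idea of the proof.}
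By a theorem of Fox \cite{Fox}, $\overline\Omega$ is diffeomorphic to the sphere $S^3$ with a thickened graph removed. The sphere carries a flow whose return map is the cat map; it comes from the same surgery that is used in \cite{JZ} to obtain $\T^3$. We place the thickened graph in this stream as an obstacle. A mirror symmetry, of the kind introduced by Wilson \cite{Wilson}, ensures that particles are delayed by the obstacle but leave it on their original paths. The return map thus stays linear, however complicated $\Omega$ is.

The decay estimate amounts to excluding approximate eigenfunctions. At frequency zero, an integration by parts and the hyperbolicity of the cat map give the result up to a power of $|\log\kappa|$. To remove this loss we follow upstream the fluid that feeds the boundary layer. It forms sheets thinner than $\sqrt\kappa$, on which the scalar cannot concentrate without being dissipated. Nonzero frequencies are excluded by Hopf's argument and a non-integrability property of the return time, in the spirit of \cite{Dol}.

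\medskip
\noindent\textbf{Outline of the paper.}
In \S\ref{sec:crit} we prove the second point and reduce the first to a resolvent bound. The flow is built in \S\ref{sec:flow}, and the resolvent bound is proved in \S\ref{sec:proof}. Throughout,
\[
\ell=\kappa^{1/3},\qquad L=|\log\kappa|,
\]
$\|\cdot\|$ is the $L^2$ norm, and implicit constants do not depend on $\kappa$.

\section{Approximate eigenfunctions and enhanced diffusion time-scales}\label{sec:crit}

\subsection{The wall limits the rate}
We prove the second point of Theorem \ref{thm:main}. Let $D=\dist(\cdot,\de\Omega)$. On the wall the tangential derivatives of $\uu$ vanish, so incompressibility gives $\de_\nu\uu\cdot\nu=0$. Hence $|\uu\cdot\nabla D|\lesssim D^2$ near $\de\Omega$. Take a smooth $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and let $\rho_0$ be $\chi(D/\ell)$ minus its mean. Then $\|\rho_0\|\sim\ell^{1/2}$ and $\|\uu\cdot\nabla\rho_0\|+\kappa\|\Delta\rho_0\|\lesssim\ell\|\rho_0\|$. Therefore
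\[
\Big|\frac{\dd}{\dd t}\langle\rho(t),\rho_0\rangle\Big|=|\langle\rho(t),\uu\cdot\nabla\rho_0+\kappa\Delta\rho_0\rangle|\lesssim\ell\|\rho_0\|^2 ,
\]
and $\|\rho(t)\|\ge\frac12\|\rho_0\|$ for $t\le c/\ell$. Taking $t=c/\ell$ in Definition \ref{def:rate} gives $r(\kappa)\lesssim\ell$.

\subsection{Reduction to a resolvent bound}
From now on $\uu$ is smooth and steady. The operator $H=\uu\cdot\nabla-\kappa\Delta$, with domain $D(H)=\{f\in H^2(\Omega):\de_\nu f=0\}$, is m-accretive on $L^2$ and on the subspace of mean-free functions. Wei's theorem for m-accretive operators \cite[Theorem 1.3]{Wei} gives, on this subspace,
\begin{equation}\label{eq:wei}
\|\e^{-tH}\|\le\e^{\pi/2-t\sigma},\qquad
\sigma=\inf\Big\{\|(H-i\lambda)f\|:\ \lambda\in\R,\ f\in D(H),\ \int_\Omega f=0,\ \|f\|=1\Big\}.
\end{equation}
Our task is to find $\uu$ for which $\sigma\gtrsim\ell$. We record two general estimates.

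\begin{lemma}\label{lem:basic}
For $f\in D(H)$ and $\lambda\in\R$,
\[
\kappa\|\nabla f\|^2\le\|(H-i\lambda)f\|\,\|f\|,\qquad
\|(\uu\cdot\nabla-i\lambda)f\|^2\lesssim\kappa\|\nabla f\|^2+\|(H-i\lambda)f\|^2 .
\]
\end{lemma}

\begin{proof}
Pairing with $f$ gives the first bound. Integration by parts shows that
\[
\operatorname{Re}\langle(H-i\lambda)f,-\kappa\Delta f\rangle=\|\kappa\Delta f\|^2+O(\kappa\|\nabla f\|^2).
\]
This controls $\kappa\Delta f$, and the second bound follows.
\end{proof}

\section{Construction of the flow}\label{sec:flow}

\subsection{A flow on the sphere}
Let $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ act on $\T^2=\R^2/\mathbb Z^2$. We use orthonormal local coordinates $z=(x,y)$ in which $A=\operatorname{diag}(\Lambda,\Lambda^{-1})$ with $\Lambda>1$. The words horizontal and vertical refer to these coordinates. The field $\de_\theta$ on $\T^2\times[0,1]/((z,1)\sim(Az,0))$ preserves $\dd z\,\dd\theta$.

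Remove the closed orbit of $z=0$. Near it, write $A^\theta z=\varrho(\cos\alpha,\sin\alpha)$ and set $\zeta=\varrho\e^{2\pi i\theta}$. The equations of motion become
\[
\dot\zeta=(\log\Lambda\,\cos2\alpha+2\pi i)\zeta,\qquad \dot\alpha=-\log\Lambda\,\sin2\alpha ,
\]
and the volume has constant density in $(\zeta,\alpha)$. Both extend smoothly when the circle $\zeta=0$ is added, as in \cite{JZ}.

The resulting closed manifold is $S^3$, and the added circle is the figure-eight knot; compare \cite{BW}. Indeed, it is an open book whose page is a punctured torus, and $A=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$ is the product of two Dehn twists of opposite signs. No twist around the puncture is added, because both $A^\theta$ and the isotopy that flattens the two shears near $0$ pass through matrices with nonnegative entries. The open book is thus a plumbing of two Hopf bands.

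\subsection{Position of the obstacle}
Fox's theorem \cite{Fox} states that a compact connected three-dimensional submanifold of $S^3$ can be re-embedded so that its complement is a union of open handlebodies. So $\overline\Omega$ is diffeomorphic to the complement of an open regular neighborhood of a finite graph $\Gamma\subset S^3$. We may take all vertices of degree $1$, $2$ or $3$.

\begin{lemma}\label{lem:square}
There are a square $B\subset\T^2\setminus\{0\}$ and infinitely many horizontal segments crossing it whose images under $A^{-k}$, $k\ge1$, stay at a fixed positive distance from $B\cup\{0\}$.
\end{lemma}

\begin{proof}
A homoclinic point of a periodic orbit other than $0$ gives a horseshoe $\mathcal K$ that omits $0$. Take $z_*\in\mathcal K$ and a point $q\notin\mathcal K$ on the unstable line of $z_*$. The compact set $\mathcal K\cup\{A^{-k}q:k\ge1\}$ omits $q$ and $0$. Points of $\mathcal K$ on the stable line of $z_*$ accumulate at $z_*$, and their unstable lines cross any small square $B$ around $q$. The $k$-th preimages of these crossings are close to $A^{-k}q$ for bounded $k$, and close to $\mathcal K$ for all larger $k$.
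\end{proof}

Move $\Gamma$ into $B\times(\frac13,\frac23)$ by an isotopy and draw it as a rectilinear diagram, subdividing edges where needed. Each edge is then a smooth graph over a horizontal or vertical segment, with $\theta$ constant near its ends. Edges at a common vertex have different directions, and no vertex lies above or below another point of $\Gamma$. After reparametrizing the $y$-axis, all vertices project to the segments of Lemma \ref{lem:square}.

Let $S\supset\Gamma$ be a thin surface transverse to $\de_\theta$, on which $\theta$ is constant near each vertex. We give it the flat metric induced by the projection to $B$. A point near $S$ is written $(p,s)$, where $p\in S$ and $s\in[-s_*,s_*]$ is the height above $p$. Here $s_*$ is small. In these coordinates the field is $\de_s$ and the volume is $\dd p\,\dd s$.

\subsection{Flow past the obstacle}
Let $U=\{p\in S:\dist(p,\Gamma)<r\}$ with $r$ small. We define a field $Z$ and a function $P_1$ on $U$. Within distance $2r$ of a vertex, in coordinates centered there, put
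\[
Z=x\de_x+y\de_y,\qquad P_1=x^2+y^2 .
\]
Along an edge, with arc length $\xi\in[0,l]$ and normal coordinate $\eta$, put
\[
Z=a(\xi)\de_\xi+(2-a'(\xi))\eta\de_\eta,\qquad P_1=2\int_0^\xi a+\eta^2 .
\]
Here $a$ is smooth and odd about $l/2$, equals $\xi$ on $[0,2r]$, is positive on $(0,l/2)$, and satisfies $a'\le1$ and $a'(l/2)<0$. The definitions agree on overlaps. We have $\operatorname{div}Z=2$, and $ZP_1>0$ wherever $Z\ne0$. The backward flow $Z^{-t}$ preserves $U$ and $\Gamma$, and multiplies the distance to $\Gamma$ by at most $\e^{-t}$.

Choose a smooth $\chi\ge0$ on $U$ that vanishes near $\Gamma$ and equals $1$ at distances above $r/2$. Then $P_2=\int_0^\infty\chi\circ Z^{-t}\,\dd t$ is smooth and $ZP_2=\chi$. For small $\delta$, the function $P=\delta P_1+P_2/\delta$ is less than $1$ on $\Gamma$, and $\{P\le3\}$ is compact in $U$. Set
\[
\Theta=P(p)+(2s/s_*)^2,\qquad M=S^3\setminus\{\Theta<1\},\qquad \Pi=M\cap\{P\le3,\ |s|\le s_*\}.
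\]
The field $Z+s\de_s$ is transverse to $\{\Theta=1\}$, and its backward flow shrinks $\{\Theta\le1\}$ onto $\Gamma$. Thus $\{\Theta\le1\}$ is a regular neighborhood of $\Gamma$, and $M$ is diffeomorphic to $\overline\Omega$.

Let $g=\gamma(\Theta)$, where $\gamma$ is smooth, $\gamma(1)=0$, $\gamma'>0$ on $[1,2)$ and $\gamma=1$ on $[2,\infty)$. Extend $g$ by $1$ outside $\Pi$. We define a smooth field $X$ on $M$ by keeping the original field outside $\Pi$ and setting
\[
X=\big(g+\tfrac12Zg\big)\de_s-\tfrac12(\de_sg)Z\qquad\text{in }\Pi .
\]
A direct computation shows that $X$ is divergence-free, that $s\mapsto-s$ reverses it, and that
\begin{equation}\label{eq:plug}
Xg=g\,\de_sg,\qquad s\,\de_sg\ge0,\qquad Xs\ge g,\qquad Xs+|\de_sg|\gtrsim1 .
\end{equation}
For the last bound, note that $Xs$ vanishes only where $g=0$ and $Z=0$. At such points $P<1$, so that $s\ne0$ and $\de_sg\ne0$. For the same reason we may fix $s_1\in(0,s_*/4)$ with
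\begin{equation}\label{eq:belt}
Xs\gtrsim1\qquad\text{for }|s|\le2s_1 .
\end{equation}

Put $n=\sqrt g$. By \eqref{eq:plug}, along the orbit entering at $(p_0,-s_*)$ we have $p=Z^{\log(1/n)}(p_0)$. Since $p$ stays in $U$,
\begin{equation}\label{eq:depth}
n\gtrsim\dist(p_0,\Gamma).
\end{equation}
If $p_0\notin\Gamma$, the orbit therefore reaches $s=0$, and by symmetry it leaves at $(p_0,s_*)$. The same reasoning shows that every point of $\Pi$ with $g>0$ and $p\notin\Gamma$ lies on such an orbit. Consequently, up to a null set, the flow of $X$ is still a suspension over the map $A$ on $\{\theta=0\}$. Each return crosses $\Pi$ a bounded number of times, and in each crossing $g$ first decreases and then increases. By \eqref{eq:plug},
\begin{equation}\label{eq:time}
\text{the $X$-time spent in $\{n>\ell\}$ during one return is $O(L)$.}
\end{equation}

\subsection{The no-slip field}
In a collar of $\de M$, replace the normal coordinate $g$ by $n$. This gives a diffeomorphic manifold, on which all previously smooth functions are still smooth. So is $X$, because $Xn=\frac12n\,\de_sg$. If $m$ denotes the volume preserved by $X$, then $m/n$ is now a smooth positive volume, as $\dd g=2n\,\dd n$. It is preserved by the field $nX$, which vanishes on $\de M$.

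Let $\tau_0(z)$ be the return time of $nX$, and let $d(z)$ be the distance from $z$ to the union of $\{0\}$ and the projection of $\Gamma$. By \eqref{eq:plug} and \eqref{eq:depth}, the return takes $X$-time $O(1+|\log d|)$, and $n\gtrsim d$ along it. Gr\"onwall's inequality then bounds the derivatives of $\tau_0$ up to order three by a power of $1/d$. Hence, for some $C_0\ge1$,
\begin{equation}\label{eq:roof}
|\nabla^j\tau_0(z)-\nabla^j\tau_0(z')|\lesssim\min\{d(z),d(z')\}^{-C_0}|z-z'|,\qquad j\le2 .
\end{equation}
Fix $\epsilon>0$ with $\e^{\epsilon C_0}<\Lambda$. By the Borel--Cantelli lemma, almost every $z$ belongs to one of the sets
\[
\mathcal P_\delta=\{z:\ d(A^jz)\ge\delta\e^{-\epsilon|j|}\ \text{ for all }j\in\mathbb Z\},\qquad\delta>0 .
\]

We can add any smooth $\beta(z)\ge0$ supported away from $0$ to the return time. To do so, divide $X$ and multiply $m$ by $1+\beta(z)\chi(\theta)$, where $\chi\ge0$ is supported in $(\frac34,1)$ and has integral one. Nothing established so far is affected. We write
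\[
\tau=\tau_0+\beta,\qquad \Phi_k=\sum_{j=-k}^{k-1}\tau\circ A^j .
\]

\begin{lemma}\label{lem:twist}
One can choose $\beta$, a square $W\subset\T^2$ identified with $[-1,1]^2$ by scaling, and sets $K^\pm\subset[-1,1]$ of measure at least $1.98$, with the following property. If $k\ge1$, $|\mu|\ge400$, $h=200/|\mu|$ and $x,x+h\in K^+$, then
\[
\Big|\int_{K^-}\exp\big(i\mu[\Phi_k(x+h,y)-\Phi_k(x,y)]\big)\,\dd y\Big|\le1 .
\]
\end{lemma}

\begin{proof}
Let $W$ have half-side $\varrho$ and be centered at a non-periodic density point of some $\mathcal P_\delta$. Let $K^+$ and $K^-$ be the projections of $W\cap\mathcal P_\delta$ to the $x$-axis and the $y$-axis. For small $\varrho$ they have the required measure. Moreover, $d\circ A^j\ge\frac\delta2\e^{-\epsilon|j|}$ holds on $K^+\times[-1,1]$ for $j\ge0$, and on $[-1,1]\times K^-$ for $j\le0$. In the scaled coordinates, take for $\beta$ a fixed function supported in $[-2,2]^2$ and equal to $1+xy^2/2$ on $W$.

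Write $\Phi_k(x+h,y)-\Phi_k(x,y)=\phi_+(y)+\phi_-(y)$, where $\phi_+$ collects the terms with $j\ge0$. By \eqref{eq:roof}, $\tau_0$ contributes at most
\[
C\varrho h\sum_{j\ge0}\Lambda^{-j}(\e^{\epsilon j}/\delta)^{C_0}\lesssim\varrho h
\]
to $|\phi_+''|$ on $[-1,1]$ and to $|\phi_-|$ on $K^-$. The term $\beta\circ A^j$ contributes $h$ to $\phi_+''$ if $j=0$, and $O(\Lambda^{-|j|}h)$ to $\phi_+''$ or $\phi_-$ otherwise. It vanishes on $W$ for $0<|j|<J$, where $J\to\infty$ as $\varrho\to0$. For small $\varrho$ we conclude that $|\mu\phi_+''|\ge100$ on $[-1,1]$ and $|\mu\phi_-|\le0.01$ on $K^-$. Van der Corput's lemma gives $|\int_{-1}^1\e^{i\mu\phi_+}|\le0.8$, and the claim follows.
\end{proof}

Fix this $\beta$. By Moser's theorem for manifolds with boundary \cite{Ban}, some diffeomorphism $M\to\overline\Omega$ carries $m/n$ to a constant multiple of Lebesgue measure. We identify the two spaces, normalize $m$, and define
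\[
\uu=nX,\qquad \dd m=n\,\dd\bx .
\]
The field $\uu$ is smooth, divergence-free and zero on $\de\Omega$. Also $n\sim\dist(\cdot,\de\Omega)$ and $|Xn|\lesssim n$. Up to a constant factor, $\dd\bx=\dd z\,\dd t$ when $t$ is the time of $\uu$, and $\dd m=\dd z\,\dd t$ when $t$ is the time of $X$.

\section{Proof of Theorem \ref{thm:main}: the rate $\kappa^{1/3}$ is attained}\label{sec:proof}

All limits in this section are taken along a sequence $\kappa\to0$, on which $f$ and $\lambda$ may depend. The main step is the following statement at frequency zero.

\begin{proposition}\label{prop:zero}
Let $f\in D(H)$ be real, with $\|f\|\le1$ and $\|Hf\|=o(\ell)$. Then $\|f-c_\kappa\|\to0$ for suitable constants $c_\kappa$.
\end{proposition}

For such $f$, Lemma \ref{lem:basic} and the trace inequality give, for each fixed $K$,
\begin{equation}\label{eq:apriori}
\kappa\|\nabla f\|^2=o(\ell),\qquad \int_{n<K\ell}f^2\,\dd\bx\lesssim K\ell\,\|f\|\,\|f\|_{H^1}=o(1).
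\end{equation}

We pass to the cross-section through the layer $0\le\theta\le\frac14$, where $\uu=X=\de_\theta$. For $f\in H^1(\Omega)$ and $\lambda\in\R$, set
\begin{equation}\label{eq:F}
F(z)=4\int_0^{1/4}\e^{-i\lambda\theta}f(z,\theta)\,\dd\theta .
\end{equation}
On this layer the map $(z,\theta)\mapsto\bx$ has derivative $O(1/|z|)$. Together with the Sobolev inequality, this gives $\||z|\nabla F\|+\|F\|_{L^4}\lesssim\|f\|_{H^1}$. Treating separately the disc $|z|<|v|^{2/3}$ and its complement, we obtain
\begin{equation}\label{eq:transl}
\|F(\cdot+v)-F\|\lesssim|v|^{1/3}\|f\|_{H^1}.
\end{equation}

\subsection{Frequency zero: an estimate with a logarithmic loss}

\begin{lemma}\label{lem:log}
For $f$ as in Proposition \ref{prop:zero}, there are bounded constants $c_\kappa$ with
\begin{equation}\label{eq:log}
\int_\Omega|f-c_\kappa|^2\,\dd m\lesssim\ell L^4 .
\end{equation}
\end{lemma}

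\begin{proof}
Let $\chi$ be a smooth function of $n/\ell$, equal to $0$ for $n\le\ell/2$ and to $1$ for $n\ge\ell$. Multiply $nXf=Hf+\kappa\Delta f$ by $\chi^2Xf$ and integrate by parts. Since $\nabla X$ and $\operatorname{div}(\chi^2X)$ are bounded,
\[
\int\chi^2|Xf|^2\,\dd m=\int\chi^2Hf\,Xf\,\dd\bx-2\kappa\int\chi(\nabla\chi\cdot\nabla f)Xf\,\dd\bx+O(\kappa\|\nabla f\|^2).
\]
We have $|\nabla\chi|\lesssim1/\ell$ and $\kappa^2\ell^{-3}=\kappa$. Young's inequality therefore gives
\[
\int_{n>\ell}|Xf|^2\,\dd m\lesssim\ell^{-1}\|Hf\|^2+\kappa\|\nabla f\|^2\lesssim\ell .
\]
Let $f_1$ be $f$ times a similar cutoff, equal to $0$ for $n\le\ell$ and to $1$ for $n\ge2\ell$. Since $|Xn|\lesssim n$, we also have $\int|Xf_1|^2\dd m\lesssim\ell$.

Let $G(z)$ be the integral of $|Xf_1|$ along the $X$-orbit from $(z,0)$ to $(Az,\frac14)$. By \eqref{eq:time} and the Cauchy--Schwarz inequality, $\|G\|^2\lesssim\ell L$. Define $F$ by \eqref{eq:F} with $\lambda=0$. Then $|f_1-F(z)|\le G(z)$ on this piece of orbit, and so $|F\circ A-F|\le G$.

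Let $v$ be a vertical or horizontal vector with $|v|\le2$. We compare $F$ with $F\circ A^k$ in the first case and with $F\circ A^{-k}$ in the second. By \eqref{eq:transl},
\[
\|F(\cdot+v)-F\|\lesssim k\|G\|+\Lambda^{-k/3}\ell^{-1}\lesssim(\ell L^3)^{1/2},
\]
if $k$ is about a large multiple of $L$. Every translation of $\T^2$ is a composition of two such translations. Averaging over all of them gives $\|F-c_\kappa\|^2\lesssim\ell L^3$, where $c_\kappa$ is the mean of $F$. Using \eqref{eq:time} again,
\[
\int_{n>2\ell}|f-c_\kappa|^2\,\dd m\lesssim L\big(\|F-c_\kappa\|^2+\|G\|^2\big)\lesssim\ell L^4 .
\]
The region $n\le2\ell$ contributes $O(\ell)$.
\end{proof}

\subsection{Frequency zero: removing the logarithm}
We now prove Proposition \ref{prop:zero}. Replace $f$ by $f-c_\kappa$, so that \eqref{eq:apriori} still holds and $\int f^2\dd m\lesssim\ell L^4$. We must show that $\|f\|\to0$. For a Lipschitz function $V$, pairing $Hf$ with $Vf$ gives
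\[
\int(XV)f^2\,\dd m=2\int\big(\kappa V|\nabla f|^2+\kappa f\nabla V\cdot\nabla f-Vf\,Hf\big)\,\dd\bx .
\]
If $|V|\lesssim1$, it follows that
\begin{equation}\label{eq:mult}
\Big|\int(XV)f^2\,\dd m\Big|\le o(\ell)+o(\ell^{1/2})\big(\kappa\|f\nabla V\|^2\big)^{1/2}.
\end{equation}
We apply this with two weights. The first controls the belt $\mathcal B=\Pi\cap\{|s|\le s_1\}$, and the second controls the rest of the wall region in terms of the belt.

\medskip
\noindent\textbf{A weight on the incoming fluid.}
Put $N=\max\{n,\ell\}$ and $w=\sqrt{\kappa/N}$. The length $w$ is the local diffusive scale, and $w\le\ell\le N$. For each edge, let $\tilde a$ be the Lipschitz function obtained from $|a|$ by making it constant on a short interval centered at $l/2$ where $a'<0$. On $\Pi$ define
\[
Q=\begin{cases}\max\{|x|,w\}\max\{|y|,w\}&\text{near a vertex},\\ \max\{\tilde a(\xi),w\}\max\{|\eta|,w\}&\text{along an edge},\end{cases}
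\qquad I=(N/\ell)^{9/5}\,Q\,\e^{C_1(s+s_*)} .
\]
We call \emph{core} the set where one of the two factors of $Q$ equals $w$. Outside the core, $Q$ depends only on $p$ and $2\le Z\log Q\lesssim1$. There \eqref{eq:plug} gives
\[
X\log I\ge\tfrac1{10}|\de_sg|+C_1Xs\qquad\text{for }s\le0 .
\]
By \eqref{eq:plug} and \eqref{eq:belt}, we can fix $C_1$ so that $X\log I\gtrsim1$ outside the core for all $s\le2s_1$.

Next we extend $I$ upstream from each vertex. Label the orbits by the coordinates $(x,y)$, centered at the vertex, at which they reach $s=-s_*$. Let $\vartheta\le0$ be the height $\theta$, continued along the orbit and normalized to vanish there. On the tube
\[
|x|\le r_1,\qquad|y|\le r_1\Lambda^{\vartheta},\qquad\sqrt\kappa\le\Lambda^{\vartheta}\le1,
\]
we set
\[
I=\kappa^{-3/5}\Lambda^{\vartheta/10}\max\{|x|,\sqrt\kappa\,\Lambda^{-\vartheta}\}\max\{|y|,\sqrt\kappa\},
\]
and we let the core be $\{\Lambda^\vartheta|x|\le\sqrt\kappa\}$. The two definitions of $I$ agree at $\vartheta=0$.

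By Lemma \ref{lem:square}, for a small fixed $r_1$ the tubes stay away from the knot and meet $\Pi$ only at $\vartheta=0$. They are embedded and disjoint, because a point of a tube flows inside it until it first enters $\Pi$. In them $w=\sqrt\kappa$, and $(\Lambda^\vartheta x,\Lambda^{-\vartheta}y,\vartheta)$ are uniformly smooth local coordinates.

Let $\mathcal D$ be the union of $\Pi$ and the tubes, and let $\mathcal C\subset\mathcal D$ be the whole core. For small $\kappa$, the formulas yield the following properties.
\begin{enumerate}
\item[(i)] $|X\log I|\lesssim1$ and $|\nabla\log I|\lesssim1/w$. Outside $\mathcal C$, we have $X\log I\gtrsim1$ in the tubes and in $\Pi\cap\{s\le2s_1\}$.
\item[(ii)] $I\gtrsim\kappa^{-1/20}$ on $\de\mathcal D\cap\Omega$, except on the top face $s=s_*$. Indeed $n=1$ there, the product of the two maxima is $\gtrsim\sqrt\kappa$, and $\Lambda^{\vartheta/10}\ge\kappa^{1/20}$ in the tubes.
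\item[(iii)] Fix $K\ge1$. Consider a point of $\mathcal C$, in a tube or with $s\le2s_1$, at which $I\le\kappa^{-1/50}$ and $n\ge C_K\ell$, where $C_K$ is large. The ball of radius $Kw$ around it lies in $\mathcal D$. On this ball, $n$ varies by a bounded factor, $I$ varies by a factor $O(K^2)$, and $\mathcal C$ fills a fraction $O(1/K)$ of the volume.
\end{enumerate}
To check (iii), note that each of the two maxima varies by a factor $O(K)$, so that (ii) keeps the ball inside $\mathcal D$. The volume bound holds because the core lies within distance $O(w)$ of the surfaces $x=0$, $y=0$ and $\eta=0$. These surfaces are transverse to $\de\Omega$, being tangent to $Z+s\de_s$.

\medskip
\noindent\textbf{Contribution of the belt.}
Let $\psi(s)$ be smooth and nonincreasing, with $\psi=1$ for $s\le-2s_1$, $\psi=0$ for $s\ge2s_1$, and $\psi'<0$ on $[-s_1,s_1]$. Put $\psi=1$ in the tubes. On $\mathcal D$ define
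\[
\Psi=\frac1{1+I^{1/4}},\qquad V=\psi\,(\Psi-\kappa^{1/200})_+,\qquad\omega=\frac{\psi I^{1/4}}{(1+I^{1/4})^2},
\]
and extend $V$ and $\omega$ by zero. By (ii), $V$ is Lipschitz. By (i) and \eqref{eq:belt},
\begin{equation}\label{eq:XV}
-XV\ge c\,\omega+c\,\Psi\one_{\mathcal B}-C\omega\one_{\mathcal C}-C\kappa^{1/200},\qquad\kappa|\nabla V|^2\lesssim N\omega+\kappa .
\end{equation}
Write $E=\int\omega f^2\dd m$. We claim that for each fixed $K$,
\begin{equation}\label{eq:core}
\int_{\mathcal C}\omega f^2\,\dd m\le CK^{-1/2}E+o(\ell),
\end{equation}
with $C$ independent of $K$.

The part of $\mathcal C$ where $n<C_K\ell$ contributes $o(\ell)$, by \eqref{eq:apriori}. So does the part where $I>\kappa^{-1/50}$, by \eqref{eq:log}, since $\omega\le\kappa^{1/200}$ there. Cover the remaining points at which $\omega\neq0$ by balls $b$ as in (iii), with bounded overlap. The Poincar\'e inequality gives
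\[
\int_{\mathcal C\cap b}f^2\,\dd\bx\lesssim\frac1K\int_bf^2\,\dd\bx+K^2w^2\int_b|\nabla f|^2\,\dd\bx .
\]
On $b$ we have $nw^2\lesssim\kappa$ and $\sup_b\omega\lesssim K^{1/2}(\inf_b\omega+K\ell)$, where the term $K\ell$ accounts for the variation of $\psi$. Multiply by $\sup_b(n\omega)$ and sum over the balls. The result is bounded by a constant times
\[
K^{-1/2}E+K^{1/2}\ell\int f^2\,\dd m+K^2\kappa\|\nabla f\|^2 ,
\]
which proves \eqref{eq:core}.

Insert \eqref{eq:XV} and \eqref{eq:core} into \eqref{eq:mult}. Since $\kappa\|f\nabla V\|^2\lesssim E+\ell$, we find
\[
E+\int_{\mathcal B}\Psi f^2\,\dd m\le CK^{-1/2}E+o(E+\ell).
\]
For large $K$, the left side is therefore $o(\ell)$. On $\mathcal B$ we have $\Psi\gtrsim(\ell/N)^{9/20}\ge\ell/N$. Recalling \eqref{eq:apriori} and $\dd m=n\,\dd\bx$, we conclude that
\begin{equation}\label{eq:beltsmall}
\int_{\mathcal B}f^2\,\dd\bx\to0 .
\end{equation}

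\medskip
\noindent\textbf{Contribution of the rest of the domain.}
Now take $V=\ell\,\varphi(s)\chi(n)/N$. Here $\varphi$ is smooth with $\varphi(s)=1/s$ for $|s|\ge s_1$, and $\chi$ equals $1$ for $n\le\frac12$ and $0$ for $n\ge\frac34$. This weight is supported in $\Pi$, and satisfies $|V|\lesssim1$, $|\nabla V|\lesssim1/\ell$ and $n|XV|\lesssim\ell$. On $\mathcal R=\{\ell<n<\frac12\}\setminus\mathcal B$, \eqref{eq:plug} gives
\[
-nXV=\ell\Big(\frac{Xs}{s^2}+\frac{\de_sg}{2s}\Big)\gtrsim\ell .
\]
Hence \eqref{eq:mult} implies $\int_{\mathcal R}f^2\dd\bx\lesssim\int_{\Omega\setminus\mathcal R}f^2\dd\bx+o(1)$. The right side tends to zero, by \eqref{eq:apriori} on $\{n\le\ell\}$, by \eqref{eq:log} on $\{n\ge\frac12\}$, and by \eqref{eq:beltsmall} on $\mathcal B$. Proposition \ref{prop:zero} is proved.

\subsection{Arbitrary frequencies}
Suppose that the first point of Theorem \ref{thm:main} fails for our field. By \eqref{eq:wei}, along a sequence $\kappa\to0$ there are $\lambda\in\R$ and mean-free $f\in D(H)$ with
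\[
\|f\|=1,\qquad\|(H-i\lambda)f\|=o(\ell).
\]

\noindent\textbf{The modulus.}
Uniformly for $t\le1/\ell$ we have $\|\e^{-tH}f-\e^{-i\lambda t}f\|\to0$. The semigroup preserves positivity, so
\[
\langle\e^{-tH}|f|,|f|\rangle\ge|\langle\e^{-tH}f,f\rangle|\to1 .
\]
It is also contractive, whence $\|\e^{-tH}|f|-|f|\|\to0$. The function $f_0=\ell\int_0^{1/\ell}\e^{-tH}|f|\,\dd t$ then satisfies $\|f_0-|f|\|\to0$ and $\|Hf_0\|=\ell\,\||f|-\e^{-H/\ell}|f|\|=o(\ell)$. Proposition \ref{prop:zero} shows that
\begin{equation}\label{eq:modulus}
|f|\to|\Omega|^{-1/2}\qquad\text{in }L^2 .
\end{equation}

\medskip
\noindent\textbf{The phase.}
Lemma \ref{lem:basic} gives $\|(\uu\cdot\nabla-i\lambda)f\|\lesssim\ell^{1/2}$ and $\|f\|_{H^1}\lesssim1/\ell$. Define $F$ by \eqref{eq:F}. Integrating along the orbits of $\uu$ and using \eqref{eq:modulus}, we get
\[
|F|\to|\Omega|^{-1/2}\ \text{ in }L^2(\T^2),\qquad\|F\circ A-\e^{i\lambda\tau}F\|_{L^1}\lesssim\ell^{1/2}.
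\]
Let $k$ be about a large multiple of $L$, and set
\[
S_+=\sum_{j=0}^{k-1}\tau\circ A^j,\qquad S_-=-\sum_{j=-k}^{-1}\tau\circ A^j,\qquad F_\pm=\e^{i\lambda S_\pm}F .
\]
Then $\|F_\pm-F\circ A^{\pm k}\|_{L^1}\lesssim L\ell^{1/2}$. By \eqref{eq:transl},
\begin{equation}\label{eq:hopf}
\|F_+(\cdot+v)-F_+\|_{L^1}+\|F_-(\cdot+v')-F_-\|_{L^1}\to0 ,
\end{equation}
uniformly over vertical $v$ and horizontal $v'$ of length at most $2$. Passing to a subsequence, we are in one of two cases.

Assume first that $\lambda\to0$. For fixed $v,v'$ and almost every $z$, the points $z$, $z+v$ and $z+v'$ lie in some $\mathcal P_\delta$. By \eqref{eq:roof}, the differences $S_+(z+v)-S_+(z)$ and $S_-(z+v')-S_-(z)$ are then bounded independently of $k$. So \eqref{eq:hopf} holds with $F$ in place of $F_\pm$, for each fixed $v,v'$. Averaging over translations, we find constants $c_\kappa$ with $\|F-c_\kappa\|_{L^1}\to0$ and $|c_\kappa|\to|\Omega|^{-1/2}$. Integration along orbits shows that $f-c_\kappa\to0$ in measure on $\Omega$, and hence in $L^1$. This is impossible, since $f$ is mean-free.

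Assume next that $|\lambda|$ is bounded below. We have $F_+=\e^{i\lambda\Phi_k}F_-$, and $|F_\pm|$ converges to a positive constant. Thus \eqref{eq:hopf} implies
\[
\exp\big(i\lambda[\Phi_k(z+v+v')-\Phi_k(z+v)-\Phi_k(z+v')+\Phi_k(z)]\big)\to1
\]
in $L^1(\T^2)$, uniformly in $v,v'$. The same is true with $\mu=q\lambda$ in place of $\lambda$, for any fixed integer $q$. Choose $q$ so that $|\mu|\ge400$. In the coordinates of Lemma \ref{lem:twist}, take $v'=(h,0)$ with $h=200/|\mu|$. The set $J=K^+\cap(K^+-h)$ has measure at least $1$. Integrating over $z\in J\times K^-$ and over those $v$ for which $z+v\in J\times K^-$, we obtain
\[
\frac1{|J|}\int_J\Big|\int_{K^-}\exp\big(i\mu[\Phi_k(x+h,y)-\Phi_k(x,y)]\big)\,\dd y\Big|^2\dd x\to|K^-|^2>3 .
\]
Lemma \ref{lem:twist} bounds the left side by $1$, a contradiction.

Therefore $\sigma\gtrsim\kappa^{1/3}$ for small $\kappa$, and \eqref{eq:wei} completes the proof of Theorem \ref{thm:main}.\qed

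\end{document}
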